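\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title{Energy bounds in chiral conformal field theory:\\ from unitarity to strong locality}
\author{Claude}
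\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every simple unitary vertex operator superalgebra satisfies polynomial energy bounds and is strongly local, and that each of its unitary modules integrates to a representation of the resulting conformal net.
In the even case the first statement is a conjecture of Carpi, Kawahigashi, Longo and Weiner.
No rationality, cofiniteness or finite generation is assumed.
The results follow from one scale-invariant estimate for vertex operators, which we prove by a compactness argument based on reflection positivity.
Together with work of Henriques and Tener, they show that simple unitary vertex operator algebras are in bijection with conformal nets, and that all of them have bounded localized vertex operators.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview and context}

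A unitary chiral conformal field theory can be described by its fields, which form a unitary vertex operator algebra (VOA), or by its bounded local observables, which form a conformal net.
The two descriptions are expected to be equivalent, and so are their representation theories.
To pass from fields to observables one must solve three analytic problems.
Smeared vertex operators must be controlled by the energy, fields with disjoint supports must generate commuting von Neumann algebras, and modules must give normal representations of these algebras.

Carpi, Kawahigashi, Longo and Weiner call a simple unitary VOA \emph{strongly local} if the first two requirements are met.
They verified this for many examples, and conjectured that it always holds \cite[Conj.~8.18]{CKLW}.
Their framework was extended to superalgebras in \cite{CGH}.

Tener introduced a geometric alternative, the condition of \emph{bounded localized vertex operators} \cite{Ten19a,Ten19b}.
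He showed in \cite{Ten19b} that if $V$ satisfies this condition and $W\subset V$ is a unitary subalgebra, then the $W$-modules occurring inside $V$ integrate to representations of the net of $W$.
He also verified the condition for all WZW models and for certain simple current extensions of code type.
Further families of algebras and modules were treated in \cite{Gui20,CTW}.

The strongest results to date are of two kinds.
A recent preprint of OpenAI \cite{OAI} proves strong locality, and integrates all unitary modules, for \emph{strongly rational} unitary VOAs.
Following an approach of Carpi and Tomassini \cite{CT}, it obtains energy bounds from $C_2$-cofiniteness and the convergence of trace functions.
In the other direction, Henriques and Tener proved that every conformal net comes from a unitary VOA \cite{HT25,HT26a}.
They also proved that strong locality is equivalent to bounded localized vertex operators and to several other regularity conditions, and they leave as a conjecture that these conditions always hold \cite{HT26b}.

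In this article we solve all three problems using only the axioms of a unitary vertex operator superalgebra.

\subsection{Main results}

Let $V$ be a simple unitary vertex operator superalgebra.
For a unitary module $M$, let $M_{\le E}$ be the span of the $L_0$-eigenvectors with eigenvalue at most $E$.
Our basic result estimates a field at a point of the unit circle.

\begin{thmalpha}\label{thm:A}
For every $a\in V$ of conformal weight $d$ there is a constant $C$ such that
\begin{equation}\label{eq:main}
|\ip{\xi',Y^M(a,1)\xi}|\le C E^{d}\,\norm{\xi'}\,\norm{\xi}
\end{equation}
for all unitary modules $M$, all $E\ge1$ and all $\xi,\xi'\in M_{\le E}$.
In particular, $V$ and all of its unitary modules satisfy polynomial energy bounds.
\end{thmalpha}

The exponent is optimal.
Indeed, the modes of a quasi-primary $a$ of weight $d>0$ satisfy $\norm{a_{-m}\Omega}^2=\binom{m+d-1}{2d-1}\norm a^2$, and the sum over $m\le E$ grows like $E^{2d}$.

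For an interval $I\subset S^1$, let $\cA_M(I)$ be the von Neumann algebra on the completion $\cH_M$ generated by the closures of the smeared fields $a[g]$ with $\supp g\subset I$.

\begin{thmalpha}\label{thm:B}
For every unitary module $M$, the algebras $\cA_M(I)$ and $\cA_M(J)$ supercommute when $I$ and $J$ are disjoint.
In particular, every simple unitary vertex operator superalgebra is strongly (graded-)local.
\end{thmalpha}

By \cite[Thm.~6.8]{CKLW} and its graded version in \cite{CGH}, it follows that $\cA_V$ is a (graded-local) conformal net.

\begin{thmalpha}\label{thm:C}
Every unitary module $M$ is strongly integrable.
That is, there are compatible normal $*$-homomorphisms $\pi^M_I:\cA_V(I)\to\cA_M(I)$ which take the closure of $a[g]$ on $V$ to the closure of $a[g]$ on $M$ whenever $\supp g\subset I$.
\end{thmalpha}

Combining these theorems with the work of Henriques and Tener gives the following.
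We call a module, or a representation of a net, \emph{discrete} if $L_0$ has discrete spectrum and finite-dimensional eigenspaces.

\begin{coralpha}\label{cor:D}
The map $V\mapsto\cA_V$ is a bijection from isomorphism classes of simple unitary vertex operator algebras to isomorphism classes of conformal nets.
For every such $V$:
\begin{enumerate}
\item $V$ has bounded localized vertex operators;
\item $\sum_n r^n\dim V_n<\infty$ for $0\le r<1$;
\item $M\mapsto\pi^M$ is a bijection between the unitary equivalence classes of discrete unitary $V$-modules and of discrete representations of $\cA_V$.
\end{enumerate}
\end{coralpha}

Thus, for even $V$, the analytic hypothesis can be deleted from the theorems of \cite{Ten19b} on submodules and local intertwiners, and its results on WZW models and code extensions become special cases of (1).
Theorem~\ref{thm:C} also removes the requirement that the module occur inside a larger algebra.

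Strong integrability is the notion of Carpi, Weiner and Xu used in \cite{Gui20,OAI}.
In \cite{Ten19b} the compatibility of $M$ with $\pi^M$ is expressed through annuli, and we do not compare the two formulations for general modules.
We also do not treat fusion products, or the sharper energy order $d-1$ for individual modes, both of which are obtained in \cite{OAI} in the strongly rational case.

\subsection{Outline of the method}

Suppose that \eqref{eq:main} fails for a primary field.
We magnify the length scale $1/E$ and divide the field by a large number.
In the limit we obtain a nonzero, reflection positive correlation function from which the identity operator has disappeared.
Let $\mu(l)>0$ be the lowest conformal weight that appears when $l$ of its points collide.
Repeated reflections, as in the chessboard estimates of statistical mechanics \cite{FILS}, show that $k$ divides $\mu(2k)$.
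On the other hand, the stress-energy tensor forces $\mu(2l)<2\mu(l)$.
So the numbers $\mu(2^{i+1})/2^i$ form an arbitrarily long, strictly decreasing sequence of positive integers below $2d$, which is impossible.

Because \eqref{eq:main} has the exact scaling exponent, it implies that a smeared field is bounded by a power of the energy in a neighborhood of its support.
The use of such \emph{local energy bounds} to prove strong locality is due to Carpi, Tanimoto and Weiner \cite{CTW}.
For Theorem~\ref{thm:C} we recover the vacuum as a scaling limit of a state of $M$, in the spirit of Roberts \cite{Rob}, using an estimate of Buchholz \cite{Buc} and an analyticity argument of Borchers \cite{Bor}.

\subsection{Structure of the article}

Section~\ref{sec:prelim} collects standard facts about fields and the stress-energy tensor.
Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections~\ref{sec:energy}, \ref{sec:locality} and \ref{sec:modules}, respectively.
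Section~\ref{sec:applications} derives Corollary~\ref{cor:D}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Unitary vertex operator superalgebras and their modules}

Throughout, $V$ is a simple unitary vertex operator superalgebra with conformal vector $\nu$ and central charge $c$, and \emph{module} means unitary module, both as in \cite[\S2.1]{Ten19b}.
Thus $V=\bigoplus_{d\in\frac12\Z_{\ge0}}V_d$ with $V_0=\C\Omega$, and $V_d$ is odd exactly when $d\notin\Z$.
A module is a $\Z/2\Z$-graded inner product space $M=\bigoplus_{h\ge0}M_h$, where $M_h=\ker(L_0-h)$ is finite-dimensional.
We write $\Gamma$ for its grading operator, and $\cH_M^\infty\subset\cH_M$ for the Fr\'echet space of smooth vectors for $L_0$.
Inner products are antilinear in the first variable.
In Sections~\ref{sec:prelim}--\ref{sec:locality}, constants $C$ never depend on the module or on the cutoff $E$.

For $a\in V_d$ we write $Y(a,z)=\sum_{m\in\Z-d}a_mz^{-m-d}$ in every module, so that $a_m$ lowers $L_0$ by $m$.
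We use the following standard facts \cite{FHL,CKLW,CGH}.

\begin{enumerate}
\item[(V1)] $V$ is spanned by the vectors $L_{-1}^ka$ with $a$ quasi-primary, and $(L_{-1}a)_m=-(m+d)a_m$ for $a\in V_d$.
If $a$ is quasi-primary, there is a quasi-primary $a^\dagger$ of the same weight with $(a_m)^*=a^\dagger_{-m}$ on every module.
The even part of $V$ is generated by $\nu$ and the even primary vectors with $a=a^\dagger$.

\item[(V2)] For $a\in V_d$ and homogeneous $b$, we have $[a_m,b_n]_\pm=\sum_{j\ge0}\binom{m+d-1}{j}(a_{(j)}b)_{m+n}$.
If $a$ is primary, then $[L_j,a_m]=((d-1)j-m)a_{j+m}$.

\item[(V3)] For $a^i\in V_{d_i}$ and $\eta,\eta'\in M$, the series $\ip{\eta',Y(a^1,z_1)\cdots Y(a^k,z_k)\eta}$ converges for $|z_1|>\dots>|z_k|>0$ to a rational function, the \emph{correlation function}.
It is graded symmetric in the pairs $(a^i,z_i)$.
Its only finite poles are at $z_i=0$ and $z_i=z_j$, and the latter have order at most $d_i+d_j$.

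\item[(V4)] Let $z_1,\dots,z_l$ depend holomorphically on $s$, with $z_i=z+sv_i+O(s^2)$.
Assume that the $v_i$ are distinct, that $z$ differs from $0$ and from the remaining points, and that $d_1+\dots+d_l\in\Z$.
Then $s^{d_1+\dots+d_l}$ times the correlation function is holomorphic at $s=0$.
Its value there is $\ip{\Omega,Y(a^1,v_1)\cdots Y(a^l,v_l)\Omega}$ times the correlation function of the remaining fields.
\end{enumerate}

Property (V4) is the leading term of the operator product expansion.
It holds because $V_0=\C\Omega$ and $V$ has no negative weights.

For $a\in V_d$ and a smooth function $g$ with $g(\theta+2\pi)=(-1)^{2d}g(\theta)$, put $\hat g_m=\frac1{2\pi}\int_0^{2\pi}g(\theta)e^{-im\theta}d\theta$.
The smeared field is, to begin with, the sesquilinear form on $M$ given by
\begin{equation}\label{eq:smear}
a[g]=\sum_m\hat g_ma_m=\frac1{2\pi}\int_0^{2\pi}g(\theta)\,e^{i\theta L_0}Y(a,1)e^{-i\theta L_0}\,d\theta .
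\end{equation}

\subsection{The stress-energy tensor}

Put $T(f)=\nu[f]$, and identify a real function $f$ with the vector field $f\partial_\theta$.
By \cite{GW,TL}, $T(f)$ is essentially self-adjoint on $\cH_M^\infty$, and acts there continuously and with continuous dependence on $f\in C^\infty(S^1)$.
The unitaries $e^{itT(f)}$ preserve $\cH_M^\infty$ and act smoothly on it.
They represent the flow of $f$ in a projective unitary representation $U$ of the universal cover of $\operatorname{Diff}_+(S^1)$.
It follows from \cite[Lem.~2.1]{Che} that $\cH^\infty_M$ is a core for every power of $T(f)$.

If $f>0$, put $\ell(f)=\frac1{2\pi}\int_0^{2\pi}d\theta/f$.
There is a diffeomorphism $\gamma$ taking $f\partial_\theta$ to $\ell(f)^{-1}\partial_\theta$, and the Schwarzian transformation law (see \cite{FH}) gives
\begin{equation}\label{eq:schwarz}
\begin{gathered}
U(\gamma)T(f)U(\gamma)^*=\ell(f)^{-1}L_0-\kappa(f),\\
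\kappa(f)=\frac{c}{48\pi}\int_0^{2\pi}\frac{f'^2}{f}\,d\theta-\frac{c}{24}\big(\hat f_0-\ell(f)^{-1}\big).
\end{gathered}
\end{equation}
In particular $T(f)\ge-\kappa(f)$, which is the inequality of Fewster and Hollands \cite{FH}.
Since $\ip{\Omega,T(f)\Omega}=0$ and $\hat f_0\,\ell(f)\ge1$, we have
\begin{equation}\label{eq:kappa}
0\le\kappa(f)\le\frac{c}{48\pi}\int_0^{2\pi}\frac{f'^2}{f}\,d\theta .
\end{equation}

\begin{Lemma}\label{lem:stress}
Let $E\ge1$ and $S=E^{-2}\sum_{|j|\le2E}\alpha_jL_j$ with $|\alpha_j|\le1$.
\begin{enumerate}
\item For $r\ge1$ and $\xi,\xi'\in M_{\le rE}$, we have $|\ip{\xi',S\xi}|\le Cr\norm{\xi'}\norm\xi$.
\item For $\delta>0$ and $\xi$ in the domain of $e^{\delta L_0/E}$, we have $\norm{S\xi}\le C_\delta\norm{e^{\delta L_0/E}\xi}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $S=E^{-1}T(f)$ with $\norm f_\infty\le5$ and $\norm{f'}_2^2\le CE$.
Taking real and imaginary parts and dividing by $10$, we may assume that $f$ is real and $|f|\le\frac12$.
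Then $L_0\pm T(f)=T(1\pm f)\ge-CE$ by \eqref{eq:kappa}, which gives (1).
For (2), let $\xi_r$ be the component of $\xi$ with energy in $[(r-1)E,rE)$.
As $S$ raises the energy by at most $2E$, part (1) gives $\norm{S\xi_r}\le C(r+2)e^{-\delta(r-1)}\norm{e^{\delta L_0/E}\xi}$.
Now sum over $r\ge1$.
\end{proof}

\section{Energy bounds}\label{sec:energy}

\subsection{Rescaled fields}

Given a module $M$ and $E\ge1$, put $H=L_0/E$.
For even $a\in V_d$ define
$$
\phi_a(w)=E^{-d}\sum_ma_me^{mw/E}=(z/E)^dY(a,z),\qquad z=e^{-w/E}.
$$
The imaginary axis corresponds to the unit circle, and the right half-plane to the punctured disk.
We have
\begin{equation}\label{eq:shift}
\phi_a(w+s)=e^{-sH}\phi_a(w)e^{sH}.
\end{equation}
Products of these fields are understood through their correlation functions, which are meromorphic and $2\pi iE$-periodic in each variable.
The main step towards Theorem~\ref{thm:A} is the following.

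\begin{Proposition}\label{prop:primary}
Let $a=a^\dagger$ be a primary vector of integer weight $d\ge1$.
There is a constant $C$ such that $\norm{\phi_a(1)\eta}\le C\norm\eta$ for all modules $M$, all $E\ge1$ and all $\eta\in M_{\le E}$.
\end{Proposition}

The proof is completed at the end of Section~\ref{sec:orders}.
Until then we fix $a$ and write $\phi=\phi_a$.
By (V1) and (V2),
\begin{equation}\label{eq:ward}
\phi(w)^*=\phi(-\bar w),\qquad [L_j,\phi(w)]=e^{-jw/E}(dj-E\partial_w)\phi(w).
\end{equation}

We remove the poles of correlation functions with the even, $2\pi iE$-periodic function
$$
q(w)=\frac{\sinh^2(w/2E)}{\sinh\big((4-w)/2E\big)\,\sinh\big((4+w)/2E\big)} .
$$
It is real on $\R$, has double zeros on $2\pi iE\Z$, and has no poles in $|\re w|<4$.
From $|\sinh(x+iy)|^2=\sinh^2x+\sin^2y$ we get, uniformly in $E\ge1$,
\begin{equation}\label{eq:q}
\begin{aligned}
|q(w)|&\le1&&\text{if }|\re w|\le2,\\
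|q(w)|&\ge c_\delta>0&&\text{if }\delta\le|\re w|\le2\text{ or }\delta\le|w|\le1.
\end{aligned}
\end{equation}
For $w\in\C^k$ and $\eta,\eta'\in M$, put $Q(w)=\prod_{i<j}q(w_i-w_j)^d$ and
$$
\Psi(w;\eta)=Q(w)\,\phi(w_1)\cdots\phi(w_k)\eta,\qquad G(w;\eta',\eta)=\ip{\eta',\Psi(w;\eta)}.
$$
By (V3), $G$ is symmetric in $w$ and holomorphic where all $|\re w_i|<2$.
A priori, $\Psi$ takes values in the algebraic completion of $M$.

\begin{Lemma}\label{lem:vectors}
On the set where all $0<\re w_i<2$, the function $\Psi$ is holomorphic with values in $\cH_M$.
For $w'\in\C^{k'}$ and $w\in\C^k$ with real parts in $(0,1]$, we have
\begin{equation}\label{eq:gram}
G(-\bar w',w;\eta',\eta)=\ip{\Psi(w';\eta'),\Psi(w;\eta)}\prod_{i,j}q(\bar w'_i+w_j)^d .
\end{equation}
\end{Lemma}

\begin{proof}
By locality, $\prod_{i<j}(z_i-z_j)^{2d}\,Y(a,z_1)\cdots Y(a,z_k)\eta$ is a Laurent series with coefficients in $M$ and exponents bounded below.
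By (V1) and (V3), the inner products of the coefficients of two such series are the Laurent coefficients of a function of $(\bar z',z)$ which is holomorphic for $0<|z'_i|,|z_j|<1$.
The Cauchy estimates show that the series converges in norm on the punctured polydisk.
Formula \eqref{eq:gram} then follows from \eqref{eq:ward}.
\end{proof}

Let $\cE\subset M_{\le E}$ be a finite-dimensional $L_0$-invariant subspace, and put
$$
N_k=\sup\big\{\norm{\Psi(w;\eta)}:\ w\in\C^k,\ \re w_i=1,\ \eta\in\cE,\ \norm\eta=1\big\},\qquad N_0=1 .
$$
The supremum is finite and attained, by periodicity.
The next lemma shows that it controls correlation functions on both sides of the imaginary axis.

\begin{Lemma}\label{lem:convex}
Let $\eta,\eta'\in\cE$ be unit vectors, and let $k\ge1$.
\begin{enumerate}
\item If $w\in\C^{2k}$ and all $|\re w_i|\le\frac12$, then $|G(w;\eta',\eta)|\le2N_k^2$.
\item If $w\in\C^k$ and all $\re w_i\in[\delta,\frac12]$ with $\delta>0$, then $\norm{\Psi(w;\eta)}\le C_{k,\delta}N_k$.
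\item There are a unit vector $\eta''\in\cE$ and $\tau\in(i\R)^k$ with $\tau_1=0$ such that $\norm{\Psi(\tau+\frac14;\eta'')}\ge N_k/3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $x\in[-1,1]^{2k}$, let $g(x)$ be the supremum of $|G(w;\eta',\eta)|$ over $\re w=x$.
It is finite by periodicity, and log-convex by the three lines theorem.
The vertices of the polytope $\{x\in[-1,1]^{2k}:\sum x_i=0\}$ have $k$ coordinates equal to $1$ and $k$ equal to $-1$.
At these vertices $g\le N_k^2$, by the symmetry of $G$, \eqref{eq:gram} and \eqref{eq:q}.
Hence $g\le N_k^2$ on the whole polytope.

If all $|\re w_i|\le\frac12$, let $s$ be the mean of the $\re w_i$.
Then $\re w-s$ lies in the polytope, and $G(w;\eta',\eta)=G(w-s;e^{-sH}\eta',e^{sH}\eta)$ by \eqref{eq:shift}.
Since $\cE$ is $H$-invariant and $0\le H\le1$ on it, we lose at most a factor $e^{1/2}$.
This proves (1).
Part (2) follows from (1), \eqref{eq:gram} and \eqref{eq:q}.

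For (3), take $(w,\eta)$ attaining $N_k$ and put $s=w_1-\frac14$.
Then $\Psi(w;\eta)=e^{-sH}\Psi(w-s;e^{sH}\eta)$, where $\norm{e^{-sH}}\le1$ and $\norm{e^{sH}\eta}\le e^{3/4}<3$.
\end{proof}

\subsection{A limiting correlation function}

Assume that Proposition~\ref{prop:primary} is false.
Then there is a sequence of triples $(M,E,\cE)$, indexed by $n$, for which $N_1\to\infty$.
(Take for $\cE$ the span of the homogeneous components of a vector violating the bound.)
Put
$$
K=4^d,\qquad \lambda_n=\max_{1\le k\le K}N_k^{1/k}\longrightarrow\infty .
$$
\emph{From now on we replace $\phi$ by $\phi/\lambda_n$ in the $n$-th term.}
Then $N_k\le1$ for all $k\le K$, with equality for some $k_0\ge1$.
After passing to a subsequence, $k_0$ is independent of $n$ and $1/E$ converges.
We fix the unit vectors $\eta_n\in\cE$ provided by Lemma~\ref{lem:convex}(3) for $k=k_0$, and write $\Psi_n(w)=\Psi(w;\eta_n)$ and $G_n(w)=G(w;\eta_n,\eta_n)$.

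Let $D=\{|w|<\frac12\}$ and $D_+=\{w\in D:\re w>0\}$.

\begin{Lemma}\label{lem:limit}
Along a subsequence, the functions
$$
F_n(w)=\ip{\eta_n,\phi(w_1)\cdots\phi(w_{2K})\eta_n}
$$
converge locally uniformly on the set of $w\in D^{2K}$ with distinct coordinates.
The limit $F$ is symmetric and not identically zero, and $F\cdot\prod_{i<j}(w_i-w_j)^{2d}$ is holomorphic on $D^{2K}$.
\end{Lemma}

\begin{proof}
The points given by Lemma~\ref{lem:convex}(3) may be too few, and may drift apart, so we have to gather them.
Consider a $k$-tuple $\tau$ of sequences in $i\R$, where $k\le K$.
Call it \emph{non-vanishing} if $\limsup_n\norm{\Psi_n(\tau+w)}>0$ for some $w\in\C^k$ with real parts in $(0,\frac12)$.

Suppose that $\tau$ is non-vanishing, and divide the $2k$ entries of $(\tau,\tau)$ into tuples $\sigma$ and $\sigma'$ of length at most $K$.
We claim that $\sigma$ is non-vanishing.
By Lemma~\ref{lem:convex}(1) and Montel's theorem, a subsequence of the functions $(w',w)\mapsto G_n(\tau+w',\tau+w)$ converges on the product of the strips $|\re w|<\frac12$.
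By \eqref{eq:gram} and \eqref{eq:q} we can choose the subsequence so that the limit is nonzero at some point $(-\bar w,w)$.
Being holomorphic, the limit is then nonzero at a point where the variables attached to $\sigma$ have positive real part and the others have negative real part.
At such a point, \eqref{eq:gram} bounds $|G_n|$ by a product $\norm{\Psi_n(\sigma+\cdot)}\,\norm{\Psi_n(\sigma'+\cdot)}$.
The second factor is bounded by Lemma~\ref{lem:convex}(2), and the claim follows.

We start with a non-vanishing tuple of length $k_0$ which has the zero sequence as an entry.
If some entry is not the zero sequence, the claim allows us to replace it by the zero sequence.
If all entries are zero and the length is less than $K$, the claim allows us to append another zero.
Hence the zero tuple of length $K$ is non-vanishing.
So a subsequence of $G_n$ converges on $D^{2K}$ to a nonzero holomorphic function.
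Finally $F_n=G_n/Q$, and $q(w)/w^2$ converges to a function without zeros on $|w|<1$.
\end{proof}

For $w\in D_+^K$ with distinct coordinates, put $\Phi_n(w)=\phi(w_1)\cdots\phi(w_K)\eta_n\in\cH_M$.
By Lemma~\ref{lem:vectors},
\begin{equation}\label{eq:RP}
F(-\bar w',w)=\lim_n\ip{\Phi_n(w'),\Phi_n(w)} .
\end{equation}
By \eqref{eq:shift} and Lemma~\ref{lem:convex}(2), we also have
\begin{equation}\label{eq:decay}
\sup_n\norm{e^{\delta H}\Phi_n(w)}<\infty\qquad\text{if }0<\delta<\min_i\re w_i .
\end{equation}

\subsection{Orders of vanishing}\label{sec:orders}

Let $1\le l\le2K$.
Let $v\in\C^l$ have distinct coordinates, and let $(y,u)\in D\times D^{2K-l}$ have distinct coordinates.
These triples $(y,v,u)$ form a connected complex manifold.
By (V4), the functions $s^{ld}F_n(y+sv,u)$ are holomorphic on a disk about $s=0$ which does not depend on $n$.
They converge uniformly on small circles, so their limit is holomorphic as well.
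Define $\mu(l)\ge0$ and the holomorphic function $R_l\not\equiv0$ by
\begin{equation}\label{eq:mu}
s^{ld}F(y+sv,u)=s^{\mu(l)}R_l(y,v,u)+O(s^{\mu(l)+1}).
\end{equation}
In the variable $v$, the function $R_l$ is symmetric and homogeneous of degree $\mu(l)-ld$.

\begin{Lemma}\label{lem:positive}
We have $\mu(1)=d$, and $\mu(l)\ge1$ for even $l$.
\end{Lemma}

\begin{proof}
The first statement holds because $F\not\equiv0$.
By (V4), the value of $s^{ld}F_n(y+sv,u)$ at $s=0$ is
$$
\lambda_n^{-l}\,\ip{\Omega,Y(a,-v_1)\cdots Y(a,-v_l)\Omega}\,\ip{\eta_n,\phi(u_1)\cdots\phi(u_{2K-l})\eta_n}.
$$
If $l$ is even, the last factor is bounded by Lemma~\ref{lem:convex}(1) and \eqref{eq:q}.
So this value tends to $0$.
\end{proof}

\begin{Lemma}\label{lem:divisible}
For $1\le k\le K$, the number $\mu(2k)$ is divisible by $k$.
\end{Lemma}

\begin{proof}
The pairs $(y,u)$ with $y\in i\R$ and $u=(-\bar u',u')$, $u'\in D_+^{K-k}$, form a totally real submanifold of maximal dimension.
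So we can fix such a pair for which $R(v):=R_{2k}(y,v,u)$ is not identically zero.
Let $v,v'\in\C^k$ have coordinates in the right half-plane.
Apply the Cauchy--Schwarz inequality in \eqref{eq:RP} to $w=(y+sv,u')$ and $w'=(y+sv',u')$, and let $s\downarrow0$.
This gives
$$
|R(-\bar v',v)|^2\le R(-\bar v',v')\,R(-\bar v,v).
$$
As $R$ is homogeneous, its zero set is invariant under rotations.
We therefore have the following rule for \emph{every} line through $0$.
If $R$ is nonzero at a configuration with $k$ points strictly on each side of the line, then it remains nonzero when the points on either one side are replaced by the mirror images of the points on the other.

Cut the plane by $k$ lines through $0$ into $2k$ open sectors of angle $\pi/k$.
Choose a configuration with one point in each sector at which $R\ne0$.
A \emph{run} is a string of consecutive sectors in which the points of neighboring sectors are mirror images in the common wall.
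Any single sector is a run.
Given a run of length $r<2k$, apply the rule to the line through the wall at one end of the run, keeping the side that contains the end sector.
This produces a run of length $2\min(r,k)$.
After finitely many steps we reach a configuration $v$ with $R(v)\ne0$ and a run of length $2k$.

A product of reflections in two adjacent walls is a rotation by $\zeta=e^{2\pi i/k}$.
So $\zeta v$ is a permutation of $v$, and
$R(v)=R(\zeta v)=\zeta^{\mu(2k)-2kd}R(v)$.
Hence $\zeta^{\mu(2k)}=1$.
\end{proof}

\begin{Lemma}\label{lem:strict}
If $1\le l\le K$ and $\mu(l)\ge1$, then $\mu(2l)<2\mu(l)$.
\end{Lemma}

\begin{proof}
Write $\mu=\mu(l)$, and suppose that $\mu(2l)\ge2\mu$.
We will show that the leading term of an $l$-fold collision gives a vector which stays bounded up to the imaginary axis, and that this is incompatible with its commutation relation with the stress-energy tensor.

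By the identity theorem we can choose $v$, $y_0\in D\cap i\R$, $w'\in D_+^K$ and $u\in D_+^{K-l}$ such that
$$
R(y,u):=R_l\big(y,v,(-\bar w',u)\big)
$$
is nonzero at $(y_0,u)$.
The function $R$ is holomorphic near this point.
For $y\in D_+$ near $y_0$, let $B_n(y)\in\cH_M$ be the coefficient of $s^\mu$ in $s^{ld}\Phi_n(y+sv,u)$, given by a Cauchy integral over a small circle.

\smallskip\noindent\emph{Step 1: $\lim_n\norm{\partial_yB_n(y)}$ stays bounded as $y\to y_0$.}
For $x\ne y$ near $y_0$, let $\Xi(x,y)$ be the coefficient of $(s's)^\mu$ in
\begin{equation}\label{eq:double}
(s's)^{ld}\,F(x-s'\bar v,\ y+sv,\ -\bar u,\ u).
\end{equation}
By Lemma~\ref{lem:limit}, $\Xi$ is holomorphic except for a possible pole of finite order along $x=y$.
By \eqref{eq:RP}, $\ip{B_n(y'),B_n(y)}\to\Xi(-\bar y',y)$ locally uniformly.

Let $y_1$ be near $y_0$, and replace $(x,y,s',s)$ in \eqref{eq:double} by $(y_1+tx,y_1+ty,ts',ts)$.
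Then $2l$ points collide at $y_1$ as $t\to0$, so the result is $O(t^{\mu(2l)})$, uniformly on a small torus $|s'|=|s|=\epsilon$.
Taking the coefficient of $(s's)^\mu$ gives
$$
t^{2\mu}\,\Xi(y_1+tx,y_1+ty)=O(t^{\mu(2l)}).
$$
Since $\mu(2l)\ge2\mu$ and $y_1$ is arbitrary, $\Xi$ has no pole.
Hence $\lim_n\norm{\partial_yB_n(y)}^2=-(\partial_x\partial_y\Xi)(-\bar y,y)$ is bounded near $y_0$.

\smallskip\noindent\emph{Step 2: the Ward identity.}
For $p\ge1$ put
$$
S=\frac1{(pE)^2}\sum_{pE<j\le2pE}e^{jy_0/E}L_j,\qquad
f(w)=-\frac1{p^2E}\sum_{pE<j\le2pE}e^{-j(w-y_0)/E}.
$$
Uniformly in $n$ and $p$, we have
\begin{equation}\label{eq:f}
|f(w)|+|f'(w)|\le C\ \text{ for }\re w\ge0,\qquad |f''(y_0+1/p)|\ge p/(2e^2).
\end{equation}
By Lemma~\ref{lem:stress}(2), with $pE$ in place of $E$, and by \eqref{eq:decay}, the norms $\norm{S^*\Phi_n(w')}$ are bounded uniformly in $n$ and $p$.
We have $S\eta_n=0$, and $[S,\phi(w)]=(f(w)\partial_w+d\,f'(w))\phi(w)$ by \eqref{eq:ward}.
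Therefore
\begin{equation}\label{eq:ward2}
\ip{S^*\Phi_n(w'),\Phi_n(w)}=\sum_{i=1}^K\big(f(w_i)\partial_{w_i}+d\,f'(w_i)\big)F_n(-\bar w',w).
\end{equation}

Fix $p$ and pass to a subsequence along which the entire functions $f$ converge locally uniformly.
We denote the limit again by $f$; it satisfies \eqref{eq:f}.
In \eqref{eq:ward2}, let $n\to\infty$, substitute $w=(y+sv,u)$, multiply by $s^{ld}$ and take the coefficient of $s^\mu$.
In the variables $(y,s,v)$,
$$
\sum_{i=1}^lf(w_i)\partial_{w_i}=f(y)\partial_y+f'(y)\sum_{i=1}^lv_i\partial_{v_i}+\sum_{i=1}^lO(s)\,\partial_{v_i}.
$$
By \eqref{eq:mu} and the homogeneity of $R_l$, the result is
$$
\lim_n\ip{S^*\Phi_n(w'),B_n(y)}
=\Big(f(y)\partial_y+\mu f'(y)+\sum_j\big(f(u_j)\partial_{u_j}+d\,f'(u_j)\big)\Big)R(y,u).
$$
Differentiate in $y$ and evaluate at $y=y_0+1/p$.
By Step 1 the left side is bounded independently of $p$, for large $p$.
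By \eqref{eq:f} the right side is $\mu f''(y)R(y,u)+O(1)$.
This is unbounded as $p\to\infty$, because $\mu\ge1$ and $R(y_0,u)\ne0$.
We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primary}]
If the proposition is false, the preceding lemmas apply.
For $0\le i\le2d$ we have $2^i\le K$; put $r_i=\mu(2^{i+1})/2^i$.
By Lemmas~\ref{lem:positive} and \ref{lem:divisible}, each $r_i$ is a positive integer.
By Lemma~\ref{lem:strict},
$$
2d=2\mu(1)>r_0>r_1>\dots>r_{2d},
$$
which is impossible.
\end{proof}

\subsection{From primary fields to all fields}

We return to the original normalization of $\phi_a$.

\begin{Lemma}\label{lem:products}
If even vectors $a\in V_d$ and $b\in V_{d'}$ satisfy \eqref{eq:main}, then so does $a_{(r)}b$ for every $r\in\Z$.
\end{Lemma}

\begin{proof}
Let $\xi,\xi'\in M_{\le E}$ be unit vectors, and put $g(w)=\ip{\xi',\phi_a(w)\phi_b(0)\xi}$.
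For $\re w=-1$ this is a convergent sum over intermediate states.
By \eqref{eq:main} and \eqref{eq:shift}, the states with energy in $[(j-1)E,jE)$ contribute at most $Cj^{d+d'}e^{-j}$.
So $|g|\le C$ on this line.
The same holds for $\re w=1$, using the other order of the factors.

The periodic function $q^{d+d'}g$ is holomorphic on $|\re w|\le1$.
By the maximum principle and \eqref{eq:q}, we get $|g(w)|\le C$ for $|w|=1$.
Now
$$
\ip{\xi',Y(a_{(r)}b,1)\xi}=\frac1{2\pi i}\oint(z-1)^r\ip{\xi',Y(a,z)Y(b,1)\xi}\,dz,
$$
where we take the contour $z=e^{-w/E}$, $|w|=1$.
Its length and its distance from $1$ are comparable to $1/E$.
So the integral is at most $CE^{d+d'-r-1}$, and $d+d'-r-1$ is the weight of $a_{(r)}b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $a$ as in Proposition~\ref{prop:primary}, the estimate \eqref{eq:main} follows from the identity $\ip{\xi',\phi_a(0)\xi}=\ip{e^H\xi',\phi_a(1)e^{-H}\xi}$.
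It is trivial for $\Omega$, and it holds for $\nu$ by Lemma~\ref{lem:stress}(1).
By (V1) and Lemma~\ref{lem:products}, it holds for all even homogeneous vectors.
Note that by \eqref{eq:smear}, the estimate \eqref{eq:main} implies
\begin{equation}\label{eq:L1}
|\ip{\xi',a[g]\xi}|\le CE^d\norm g_1\norm{\xi'}\norm\xi\qquad(\xi,\xi'\in M_{\le E}).
\end{equation}

Next let $a\in V_d$ be odd and quasi-primary.
As a form on $M_{\le E}$, $Y(a,1)$ agrees with $X=\sum_{|m|\le E}a_m$.
By (V2),
$$
X^*X+XX^*=\sum_{j=0}^{2d-1}(a^\dagger_{(j)}a)[D_jD_0],\qquad D_j(\theta)=\sum_{|m|\le E}\binom{m+d-1}{j}e^{im\theta}.
$$
We have $\norm{D_jD_0}_1\le\norm{D_j}_2\norm{D_0}_2\le CE^{j+1}$, and $a^\dagger_{(j)}a$ is even of weight $2d-j-1$.
So \eqref{eq:L1} gives $\norm{X\xi}^2\le CE^{2d}\norm\xi^2$ for $\xi\in M_{\le E}$, which proves \eqref{eq:main} for $a$.
The estimate passes to derivatives, because $Y(L_{-1}a,1)=[L_0,Y(a,1)]-dY(a,1)$.

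Finally, \eqref{eq:L1} with $g=e^{im\theta}$ shows that $a_m$ has norm at most $C(1+h+|m|)^d$ on $M_h$.
Hence $\norm{a_m\xi}\le C(1+|m|)^d\norm{(1+L_0)^d\xi}$ for all $\xi\in M$.
\end{proof}

\section{Strong locality}\label{sec:locality}

Polynomial energy bounds have the following standard consequences \cite[\S6]{CKLW}, \cite{CGH}, whose proofs apply without change to modules.
Each $a[g]$ acts continuously on $\cH_M^\infty$, and is closable with cores $M$ and $\cH_M^\infty$.
Smeared fields with disjoint supports supercommute on $\cH_M^\infty$.
If $a\in V_d$ is quasi-primary, then $a[g]$ has formal adjoint $a^\dagger[\bar g]$, and for M\"obius transformations $\gamma$, written in the coordinate $\theta$,
\begin{equation}\label{eq:mobius}
U(\gamma)\,a[g]\,U(\gamma)^*=a\big[(\gamma'^{\,d-1}g)\circ\gamma^{-1}\big].
\end{equation}
By (V1), every smeared field is a finite sum of smeared quasi-primary fields with no larger support.
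Intervals are open, nonempty and not dense.

\subsection{Local energy bounds}

\begin{Proposition}\label{prop:local}
Let $I$ and $J$ be intervals with $\bar J\subset I$.
There are a real function $f$ supported in $I$ and a constant $\beta$ with the following properties.
The operator $\Lambda=T(f)+\beta$ satisfies $\Lambda\ge1$ on every module.
For every homogeneous $a\in V$ and every $g$ supported in $J$, there are $C$ and $p\in\Z_{\ge0}$ such that
\begin{equation}\label{eq:local}
\norm{a[g]\xi}\le C\norm{\Lambda^p\xi}\qquad\text{for all modules $M$ and all }\xi\in\cH_M^\infty .
\end{equation}
\end{Proposition}

\begin{proof}
We may assume that $a\in V_d$ is quasi-primary and, after a rotation, that $-1\notin\bar I$.
Let $0<s\le1$, put $A=1+sL_0$, and fix an integer $k\ge d+1$.
Decompose $\xi$ and $\xi'$ into components with energy in $[(j-1)/s,j/s)$ and apply \eqref{eq:L1}.
For any test function $g$ this gives
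$$
|\ip{\xi',a[g]\xi}|\le Cs^{-d}\norm g_1\norm{A^k\xi'}\norm{A^k\xi}.
$$
Since $[A,a[g]]=a[isg']$, we have $A^ka[g]=\sum_r\binom kr\,a[(is)^rg^{(r)}]A^{k-r}$.
Pairing this with $A^{-k}\xi'$, we obtain
\begin{equation}\label{eq:global}
\norm{a[g]\xi}\le C\sum_{r=0}^ks^{r-d}\norm{g^{(r)}}_1\,\norm{A^{2k}\xi}.
\end{equation}

Let $\delta_s$ be the dilation $\tan(\theta/2)\mapsto s\tan(\theta/2)$, and now fix $g$ supported in $J$.
By \eqref{eq:mobius}, $U(\delta_s)a[g]U(\delta_s)^*=a[g_s]$ with $\norm{g_s^{(r)}}_1\le C_rs^{d-r}$.
Also $U(\delta_s)^*(sL_0)U(\delta_s)=T(h_s)$, where $h_s=\cos^2(\theta/2)+s^2\sin^2(\theta/2)$ and $\ell(h_s)=1/s$.
Applying \eqref{eq:global} to $g_s$, we get
\begin{equation}\label{eq:uniform}
\norm{a[g]\xi}\le C\norm{(1+T(h_s))^{2k}\xi},\qquad C\text{ independent of }s.
\end{equation}

We now deform $h_s$ away from $J$.
Choose a smooth $0\le\chi\le1$ which is supported in $I$ and equal to $1$ on $J$, and put $f_s=\chi h_s+\epsilon(1-\chi)$.
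For fixed $\epsilon>0$ the number $\ell(f_s)$ is bounded in $s$, while for fixed $s$ it tends to $\infty$ as $\epsilon\to0$.
So for small $s$ we can choose $\epsilon=\epsilon_s$ with $\ell(f_s)=1/s$, and $\epsilon_s\to0$ as $s\to0$.

Since $\ell(f_s)=\ell(h_s)$, there is a diffeomorphism $\gamma$ which takes $h_s\partial_\theta$ to $f_s\partial_\theta$ and fixes a point of $J$.
It is the identity on $J$, because $f_s=h_s$ there.
The group of compactly supported diffeomorphisms of an interval is simple, and hence generated by flows (see \cite[\S3.2]{CKLW}).
So we may take for $U(\gamma)$ a product of unitaries $e^{iT(h)}$ with $\supp h\cap\supp g=\emptyset$.
Each of these commutes with $a[g]$ on $\cH^\infty_M$, since $e^{itT(h)}a[g]e^{-itT(h)}\xi$ has derivative zero.
By \eqref{eq:schwarz}, $U(\gamma)T(h_s)U(\gamma)^*=T(f_s)+\kappa(f_s)\ge0$.
Thus \eqref{eq:uniform} gives
$$
\norm{a[g]\xi}\le C\norm{(1+\kappa(f_s)+T(f_s))^{2k}\xi}.
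$$

As $s\to0$, the functions $f_s$ converge in $C^\infty$ to $f=\chi\cos^2(\theta/2)$.
Any smooth function $h\ge0$ on the circle satisfies $h'^2\le2\norm{h''}_\infty h$, so $\kappa(f_s)$ is bounded by \eqref{eq:kappa}.
Let $\beta$ be a limit point of $1+\kappa(f_s)$, and pass to the limit.
\end{proof}

\subsection{Bounded generators}

We use the same symbols for $\Lambda$ and $a[g]$ and for their closures.
In the situation of Proposition~\ref{prop:local}, $\cH_M^\infty$ is a core for $\Lambda^p$.
So the domain of $a[g]$ contains that of $\Lambda^p$, and the operators
$$
X=a[g]\Lambda^{-p},\qquad Z=\Lambda^{-p}X
$$
are bounded.
Let $\cZ(I)$ be the set of all operators $\Lambda^{-1}$ and $Z$ obtained in this way, where $\bar J\subset I$, $a$ is quasi-primary, and $p$ is large enough for both $a[g]$ and $a^\dagger[\bar g]$.
Testing on the dense subspace $\Lambda^p\cH_M^\infty$ shows that $Z^*=\Lambda^{-p}a^\dagger[\bar g]\Lambda^{-p}$.
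Thus $\cZ(I)$ is a self-adjoint set of homogeneous operators.

\begin{Lemma}\label{lem:generators}
We have $\cA_M(I)=\cZ(I)''$.
\end{Lemma}

\begin{proof}
A unitary commuting with $\cA_M(I)$ commutes with $\Lambda$ and $a[g]$, and hence with $\cZ(I)$.
Conversely, let a unitary commute with $\cZ(I)$, and let $\supp g\subset I$.
Write $a[g]$ on $\cH_M^\infty$ as a sum of smeared quasi-primary fields, and take $p$ large.
Then the unitary commutes with $\Lambda$ and with $\Lambda^{-p}X$.
As $\Lambda^{-p}$ is injective, it commutes with $X$.
So it commutes with the closure of $X\Lambda^p$, which is $a[g]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $I_1$ and $I_2$ be disjoint.
For $i=1,2$, consider a field $Y_i=a^i[g_i]$ and associated operators $\Lambda_i,X_i,Z_i$ as in the definition of $\cZ(I_i)$, with exponent $p_i$.
The group $e^{it\Lambda_2}$ preserves $\cH_M^\infty$ and commutes there with $Y_1$ and $\Lambda_1$.
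So bounded functions of $\Lambda_2$ commute with the closed operators $Y_1$ and $\Lambda_1$, and with $X_1$ and $Z_1$.
The same holds with the indices exchanged.

Let $Y_2^\dagger$ be the formal adjoint of $Y_2$.
For $\xi\in\cH_M^\infty$ we have $X_2^*\xi=\Lambda_2^{-p_2}Y_2^\dagger\xi$.
This vector lies in the domain of $Y_1$, and
$$
Y_1X_2^*\xi=\Lambda_2^{-p_2}Y_1Y_2^\dagger\xi=\pm\Lambda_2^{-p_2}Y_2^\dagger Y_1\xi=\pm X_2^*Y_1\xi,
$$
with the minus sign exactly when both fields are odd.
Since $\cH_M^\infty$ is a core, $X_2^*Y_1\subset\pm Y_1X_2^*$.
As $X_2^*$ commutes with $\Lambda_1$, it supercommutes with $Z_1$, and hence so does $Z_2^*=X_2^*\Lambda_2^{-p_2}$.
Thus the self-adjoint sets $\cZ(I_1)$ and $\cZ(I_2)$ supercommute, and Lemma~\ref{lem:generators} completes the proof.
\end{proof}

\section{Integration of modules}\label{sec:modules}

Fix a module $M$, and put $N=V\oplus M$ and $\cB(I)=\cA_N(I)$.
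The closure of a smeared field on $N$ is the direct sum of its closures on $V$ and on $M$.
So restriction gives normal surjective homomorphisms from $\cB(I)$ to $\cA_V(I)$ and to $\cA_M(I)$.
We will show that the first of these is injective.
The key point is that the vacuum is a scaling limit of states of $M$, in the norm topology.

Let $\eta\in M_h$ be a unit vector of definite parity, let $I$ be an interval with $-1\notin\bar I$, and put $\eta_s=U(\delta_s)^*\eta$.

\begin{Proposition}\label{prop:scaling}
As $s\to0$, the states $\omega_s(x)=\ip{\eta_s,x\eta_s}$ on $\cB(I)$ converge in norm to the vacuum state $\ip{\Omega,x\Omega}$.
\end{Proposition}

We prove this in two lemmas, and then deduce Theorem~\ref{thm:C}.

\subsection{Scaling limits}

\begin{Lemma}\label{lem:cauchy}
The states $\omega_s$ converge in norm to a normal state.
\end{Lemma}

\begin{proof}
We first recall an estimate of Buchholz \cite{Buc}.
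Let $x\in\cB(J)$ be even, where $J$ is an interval of length $|J|$.
Then $x$ commutes with $e^{2\pi iL_0}$, because $e^{2\pi iL_0}\Gamma$ commutes with all smeared fields.
So
$$
y=\frac1{2\pi}\int_0^{2\pi}e^{i\theta}\,e^{i\theta L_0}xe^{-i\theta L_0}\,d\theta
$$
is the part of $x$ which lowers the energy by exactly $1$.
By Theorem~\ref{thm:B}, rotated copies of $x$ and $x^*$ commute unless the angles are within $|J|$ of each other.
Hence $\norm{[y,y^*]}\le|J|\norm x^2$.

Let $c_t$ be the squared norm of $y$ on $N_t=\ker(L_0-t)$.
Then $c_t=0$ for $t<1$, and
$$
c_{t+1}=\norm{yy^*|_{N_t}}\le c_t+\norm{[y,y^*]}.
$$
So $c_t\le t|J|\norm x^2$.
Applying this to $x$ and $x^*$, we get
\begin{equation}\label{eq:buchholz}
|\ip{\xi',x\xi}|+|\ip{\xi,x\xi'}|\le2(t|J|)^{1/2}\norm x\norm\xi\norm{\xi'}\qquad(\xi\in N_t,\ \xi'\in N_{t-1}).
\end{equation}

The states $\omega_s$ vanish on odd operators.
For even $x\in\cB(I)$, the operator $x_s=U(\delta_s)xU(\delta_s)^*$ lies in $\cB(\delta_sI)$, and $|\delta_sI|\le Cs$.
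The dilations are generated by $T(\sin\theta)=(L_1-L_{-1})/2i$.
So $s\frac{d}{ds}\omega_s(x)$ is a linear combination of matrix elements of $x_s$ between $\eta$ and $L_{\pm1}\eta$.
By \eqref{eq:buchholz}, it is at most $C_\eta s^{1/2}\norm x$ in absolute value.
Hence $\omega_s$ is Cauchy in norm as $s\to0$, and a norm limit of normal states is normal.
\end{proof}

\begin{Lemma}\label{lem:identify}
If $x$ lies in the unital algebra generated by $\cZ(I)$, then $\omega_s(x)\to\ip{\Omega,x\Omega}$.
\end{Lemma}

\begin{proof}
Let $\cP$ be the unital $*$-algebra of operators on $\cH_N^\infty$ generated by the smeared fields supported in $I$.

\smallskip\noindent\emph{Step 1: $\ip{\eta_s,A\eta_s}\to\ip{\Omega,A\Omega}$ for $A\in\cP$.}
We may assume that $A$ is a product of smeared quasi-primary fields with vectors $a^i\in V_{d_i}$, $1\le i\le k$.
We may also assume that $\sum d_i\in\Z$, since otherwise both sides vanish.
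Use the coordinate $t=\tan(\theta/2)$, and put $\varphi_i(t)=(d\theta/dt)^{d_i}e^{id_i\theta}Y(a^i,e^{i\theta})$.
Then $A$ is the integral of $\varphi_1(t_1)\cdots\varphi_k(t_k)$ against a compactly supported test function.
By \eqref{eq:mobius}, conjugation by $U(\delta_s)$ takes $\varphi_i(t)$ to $s^{d_i}\varphi_i(st)$.

The distribution $\ip{\eta,\varphi_1(t_1)\cdots\varphi_k(t_k)\eta}$ is the boundary value of the correlation function from its domain of convergence.
By (V3), for a large integer $m$ it equals
$$
P_\eta(t)\prod_{i<j}(t_i-t_j-i0)^{-m},
$$
with $P_\eta$ holomorphic near $\R^k$.
The same holds for $\Omega$.
The second factor is homogeneous, so replacing $\eta$ by $\eta_s$ replaces $P_\eta(t)$ by $s^rP_\eta(st)$, where $r=\sum d_i-m\binom k2$.

By (V4), when the $t_i$ are distinct, $s^rP_\eta(st)$ has a limit as $s\to0$ which does not depend on the module or on the unit vector $\eta$.
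Since $\Omega$ is dilation invariant, this limit is $P_\Omega(t)$.
So the Taylor series of $P_\eta$ at $0$ has no terms of degree less than $-r$, and the convergence holds in $C^\infty$ on compact sets.
This proves Step 1.

\smallskip\noindent\emph{Step 2: for $\Lambda$ as in the definition of $\cZ(I)$ and $p\ge0$, the space $\Lambda^p\cP\Omega$ is dense in $\cH_V$.}
Let $\zeta\in\cH_V$ be orthogonal to it, and let $a\in V_d$.
The distribution
$$
g\longmapsto\ip{\zeta,\Lambda^pa[g]\Omega}=\sum_{m\le-d}\hat g_m\ip{\zeta,\Lambda^pa_m\Omega}
$$
has a one-sided Fourier series and vanishes on $I$, so it is zero.
The term $m=-d$ gives $\zeta\perp\Lambda^pa$.
As $V$ is dense in $\cH_V^\infty$, which is a core for $\Lambda^p\ge1$, we get $\zeta=0$.

\smallskip\noindent\emph{Step 3: approximation by polynomials.}
Consider the bounded operators $x$ with the following property.
For all $A\in\cP$ and $\epsilon>0$, there is $A'\in\cP$ such that
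$$
\norm{(xA-A')\Omega}\le\epsilon\qquad\text{and}\qquad\limsup_{s\to0}\norm{(xA-A')\eta_s}\le\epsilon .
$$
These operators form a unital algebra.
Taking $A=1$ and using Step 1, we see that each of them satisfies the conclusion of the lemma.
So it suffices to check the property for $x=Y\Lambda^{-p}$, where $Y=1$ or $Y=a[g]$.

By Step 2, choose $B\in\cP$ with $\norm{(A-\Lambda^pB)\Omega}\le\epsilon/(1+\norm x)$.
Since $A-\Lambda^pB\in\cP$, Step 1 shows that $\norm{(A-\Lambda^pB)\eta_s}$ converges to $\norm{(A-\Lambda^pB)\Omega}$.
As $xA-YB=x(A-\Lambda^pB)$ on $\cH_N^\infty$, we may take $A'=YB$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scaling}]
The limit in Lemma~\ref{lem:cauchy} is normal.
By Lemmas~\ref{lem:identify} and \ref{lem:generators}, it agrees with the vacuum state on a $\sigma$-weakly dense $*$-subalgebra of $\cB(I)$.
\end{proof}

\subsection{Local normality}

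\begin{proof}[Proof of Theorem~\ref{thm:C}]
The kernel of the restriction $\cB(I)\to\cA_V(I)$ is $z_I\cB(I)$, where $z_I$ is the largest projection in $\cB(I)$ which vanishes on $\cH_V$.
It is even, and $z_I\le z_J$ when $I\subset J$.
By \eqref{eq:mobius}, $U(\gamma)z_IU(\gamma)^*=z_{\gamma I}$ for M\"obius transformations $\gamma$.

We use Borchers' argument \cite{Bor} to show that $z_I$ does not depend on $I$.
Let $e^{itP}$ represent the parabolic subgroup fixing one endpoint of $I$.
We may take $P\ge0$, since up to a rotation $P$ is the limit of the positive operators $T(h_s)$.
For $t$ in a half-line this subgroup maps $I$ into itself, so that $(1-z_I)e^{itP}z_I=0$.
The left side extends continuously to the closed upper half-plane and is holomorphic in its interior.
Hence it vanishes for all real $t$, and $z_I$ commutes with $e^{itP}$.
The parabolic subgroups of the two endpoints generate the M\"obius group, which is transitive on intervals.
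So $z_I=z$ is independent of $I$ and M\"obius invariant.

Suppose that $z\ne0$.
It commutes with $L_0$ and $\Gamma$ and vanishes on $\cH_V$, so it fixes a unit vector $\eta\in M_h$ of definite parity, for some $h$.
Then $\omega_s(z)=1$ for all $s$, while $\ip{\Omega,z\Omega}=0$.
This contradicts Proposition~\ref{prop:scaling}.

So each restriction $\cB(I)\to\cA_V(I)$ is an isomorphism.
Let $\pi_I^M$ be its inverse, followed by restriction to $\cH_M$.
These maps are normal, even, and compatible with inclusions of intervals.
For $\supp g\subset I$, the direct sum of the closures of $a[g]$ on $V$ and on $M$ is affiliated with $\cB(I)$.
Hence $\pi^M_I$ takes the first closure to the second.
\end{proof}

\section{Applications}\label{sec:applications}

In this section $V$ is even.
We use the following results of Henriques and Tener.

\begin{Theorem}\label{thm:HT}
\leavevmode
\begin{enumerate}
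\item \textup{\cite[Thm.~B]{HT26a}} On the vacuum space of a conformal net, $r^{L_0}$ is trace class for $0\le r<1$.
\item \textup{\cite[Thms.~A, B]{HT25}} The finite energy vectors of a conformal net $\cA$ form a simple unitary VOA $V_\cA$, whose smeared fields generate $\cA$.
If $V$ is strongly local, then $V_{\cA_V}\cong V$.
\item \textup{\cite[Thm.~5.11, Rem.~1.7]{HT26b}} A simple unitary VOA is strongly local if and only if it has bounded localized vertex operators.
\item \textup{\cite[Thm.~C]{HT25}} The finite energy vectors of a discrete representation $\pi$ of $\cA$ form a unitary $V_\cA$-module, and $\pi_I$ takes smeared fields supported in $I$ to the corresponding smeared fields of this module.
\end{enumerate}
\end{Theorem}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
By Theorem~\ref{thm:B}, every simple unitary VOA is strongly local.
The bijection, and statements (1) and (2), now follow from parts (1)--(3) of Theorem~\ref{thm:HT}.

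The map in (3) is defined by Theorem~\ref{thm:C}, and it is surjective by Theorem~\ref{thm:HT}(4).
For injectivity, let $u$ be a unitary equivalence from $\pi^M$ to $\pi^{M'}$.
It intertwines the closures of all smeared fields supported in intervals.
A partition of unity then gives $\ip{a[g]^*\xi',u\xi}=\ip{\xi',u\,a[g]\xi}$ for all $a$ and $g$, all $\xi\in M$ and all $\xi'\in M'$.
Taking $a[g]=L_0$ shows that $u$ maps $M_h$ onto $M'_h$.
Taking $g=e^{im\theta}$ shows that $u$ intertwines all modes, so it is a unitary isomorphism of modules.
\end{proof}

\end{document}
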